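# Exponential decay at every temperature for the two-dimensional $H^{2|2n}$ sigma models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-point function of the $H^{2|2n}$ sigma model on $\mathbb Z^2$ decays exponentially for every $n\ge1$ and every inverse temperature $\beta$. The correlation length is at most $\exp(C(1+\beta/n))$, with $C$ an absolute constant. For $n=1$ this is localization of Zirnbauer's model at arbitrarily weak disorder. The same proof shows that the edge-reinforced random walk and the vertex-reinforced jump process on $\mathbb Z^2$ are mixtures of positive recurrent Markov chains for all bounded initial weights. For $n=2$ we obtain exponential decay of connection probabilities in the planar arboreal gas for every $\beta$.

## 1. Introduction

### 1.1 The model

Let $V$ be a finite set and $W=(W_{xy})$ a symmetric nonnegative matrix with zero diagonal. Let $\varepsilon>0$, let $n\ge1$ be an integer, and put $a=n-\frac12$. For $t\in\mathbb R^V$ set
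$$H(t)=\operatorname{diag}(b(t))-W,\qquad b_x(t)=\sum_yW_{xy}e^{t_y-t_x}+\varepsilon e^{-t_x}.$$
In horospherical coordinates, the $t$-marginal of the $H^{2|2n}$ model has density proportional to
$$(\det H(t))^{a}\exp\Big(-\sum_{\{x,y\}}W_{xy}\cosh(t_x-t_y)-\varepsilon\sum_x\cosh t_x\Big).\tag{1.1}$$
The two-point function is
$$\tau(x,y):=\langle\eta_y\xi_x\rangle=\mathbb E\big[H(t)^{-1}(x,y)\big].\tag{1.2}$$
See [DSZ, Cr] and [DDF, Section 1]. The reader may take (1.1) and (1.2) as definitions.

### 1.2 Previous results

On $\mathbb Z^2$ with nearest-neighbour weights $W=\beta$, exponential decay is conjectured for all $n$ and $\beta$ [BH, Cr]. To my knowledge, the best previous results are the following.

**High temperature.** Disertori and Spencer [DS] proved exponential decay for $n=1$ and small $\beta$. The corresponding results for reinforced walks are in [ST, ACK]. For $n=2$, comparison with percolation treats small $\beta$ [BCHS]. Disertori, Durán Fernández and Fresta [DDF] treated all $n\ge2$ for $\beta\le c/n$.

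**All temperatures, $n=1$.** Only power-law bounds were known. They are due to Merkl and Rolles [MR] for the edge-reinforced walk, and to Sabot [Sa] and Kozma and Peled [KP] for $H^{2|2}$. They imply recurrence of the reinforced walks [SZ]. Positive recurrence is called "one of the biggest open problems" on the vertex-reinforced process in [DMR]. Bauerschmidt, Helmuth and Swan proved that the infinite-volume $\tau(x,x)$ diverges as $\varepsilon\downarrow0$, and conjectured that it has order $1/\varepsilon$ [BHS, Remark 1.9].

**All temperatures, $n\ge2$.** Power-law bounds were proved by Bauerschmidt, Crawford, Helmuth and Swan [BCHS] for $n=2$, and by Crawford [Cr] for larger $n$.

For the compact $O(N)$ models with $N\ge3$, a proof of exponential decay at all temperatures was released in 2026 [OAI]; see also [DHY]. Those results concern different models and are not used here.

### 1.3 New results

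Throughout, $c$ and $C$ are positive absolute constants whose values may change.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $n\ge1$ and $\beta>0$, and put*
$$m=\exp\big(-C(1+\beta/n)\big).$$
*Let $V\subset\mathbb Z^2$ be finite, with nearest-neighbour weights $0\le W_{xy}\le\beta$. Then the following hold for all $\varepsilon>0$ and $x,y\in V$.*

*(a) If $n=1$, then $0\le\tau(x,y)\le C\varepsilon^{-1}e^{-m|x-y|}$ and $\tau(x,x)\ge m\varepsilon^{-1}$.*

*(b) If $n\ge2$, then $0\le\tau(x,y)\le\frac{2}{2n-3}e^{-m|x-y|}$.*

Given initial weights $w_e$, the *edge-reinforced random walk* (ERRW) crosses an adjacent edge $e$ with probability proportional to $w_e$ plus the number of earlier crossings of $e$. The *vertex-reinforced jump process* (VRJP) jumps from $u$ to $v$ at rate $w_{uv}(1+\mathbf L_t(v))$, where $\mathbf L_t$ is its local time.

**Theorem 2.** *Let $0<w_e\le\beta$ on the edges of $\mathbb Z^2$, and put $m=e^{-C(1+\beta)}$. Let $(\omega_k)$ be the ERRW or the jump chain of the VRJP, started at $0$. Then $(\omega_k)$ is a mixture of reversible Markov chains whose conductances $\gamma_{uv}$ satisfy*
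$$\sup_{u\sim v}\gamma_{uv}\,e^{m|u|}<\infty\quad\text{almost surely.}$$
*These chains are positive recurrent, and $|\omega_k|=O(\log k)$ almost surely.*

The *arboreal gas* gives each spanning forest $F$ of a graph the weight $\beta^{|F|}$. The case $\beta=1$ is the uniform measure on forests.

**Corollary 3.** *For every $\beta>0$, the arboreal gas on any finite subgraph of $\mathbb Z^2$ satisfies $\mathbb P(x\leftrightarrow y)\le2e^{-m|x-y|}$, with $m=e^{-C(1+\beta)}$. The same bound holds for all weak limits of these measures. In particular, the tree containing a given vertex has finite expected size.*

*Proof.* By [BCHS], $\mathbb P(x\leftrightarrow y)=\lim_{\varepsilon\downarrow0}\tau(x,y)$ for $n=2$. Apply Theorem 1(b). The bound passes to weak limits because $\{x\leftrightarrow y\}$ is an increasing union of local events. ∎

An exponential dependence of the correlation length on $\beta/n$ is what asymptotic freedom predicts; see [CJSSS] for $n=2$. I do not prove a matching lower bound on the correlation length.

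### 1.4 Method

We define a running coupling $u(\ell)\ge0$ at scale $\ell$, with $u(1)\le C\beta/n$. For an absolute integer $M$ we prove
$$u(M\ell)\le u(\ell)-c\,\frac{u(\ell)}{1+u(\ell)}.\tag{1.3}$$
Each such step lowers $u+\log u$ by at least $c$. Hence
$$u(M^k)\le e^{2u(1)-ck}.\tag{1.4}$$
We then show that a small coupling implies exponential decay.

For $n=1$ the coupling is a mean effective conductance. It decreases because it fluctuates at every scale. For $n\ge2$ the coupling is the mean norm of the Green function in a box. It decreases because spin waves prevent one eigenvector from accounting for the norms of all the sub-boxes.

The following ideas come from earlier work.

- The random Schrödinger representation for $n=1$ is due to Sabot, Tarrès and Zeng [STZ, SZ]; see also [LW].
- Effective weights and their comparison with conductances appear in [Po]. Vertex elimination is viewed as a renormalization flow in [DMR].
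- The principle that a subadditivity defect controls fluctuations comes from stochastic homogenization [AKM].
- The finite-size criteria are in the spirit of [Si, ASFH].

## 2. The random Schrödinger representation

For $b\in\mathbb R^V$ write $H=\operatorname{diag}(b)-W$ and $G=H^{-1}$. For a field $h\in[0,\infty)^V$ define
$$\mu_a^{W,h}(db)\propto\mathbf 1_{H>0}\,(\det H)^{a-1}\exp\Big(-\tfrac12\operatorname{Tr}H-\tfrac12\langle h,Gh\rangle\Big)db.\tag{2.1}$$
The total mass is finite. For $a\ge1$ this follows from $\det H\le\prod_x b_x$, and for $a=\frac12$ from the proof of Lemma 3.1.

For $U\subset V$, a subscript denotes restriction, so $G_U$ is the $U\times U$ block of $G$. A superscript denotes the Dirichlet Green function $G^U=(H_U)^{-1}$, extended by zero. It depends on $b$ only through $b_U$. We write $\|\cdot\|$ for the $\ell^2$ norm and the operator norm.

If $H>0$, the nonnegative matrix $b^{-1/2}Wb^{-1/2}$ has spectral radius less than one. Therefore
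$$G^U(x,y)=\sum_{\substack{x=x_0,\dots,x_k=y\\ x_i\in U}}\frac{W_{x_0x_1}\cdots W_{x_{k-1}x_k}}{b_{x_0}\cdots b_{x_k}}.\tag{2.2}$$
In particular $0\le G^U(x,y)\le G(x,y)$, and so $\|G^U\|\le\|G_U\|$. Expanding both sides gives, for all real functions $f$ and $u$,
$$\langle fu,Hfu\rangle=\langle f^2u,Hu\rangle+\sum_{\{x,y\}}W_{xy}u_xu_y(f_x-f_y)^2.\tag{2.3}$$

Take $h=\varepsilon\mathbf 1$. Then $H(t)e^t=h$, so $H(t)>0$ by (2.3). The map $t\mapsto b(t)$ is a bijection onto $\{H>0\}$, with inverse $e^t=Gh$. Its Jacobian matrix has entries $-e^{-t_x}H_{xy}e^{t_y}$, and its absolute determinant is $\det H$. Also, $\frac12\operatorname{Tr}H+\frac12\langle h,Gh\rangle$ equals the sum of the hyperbolic cosine terms in (1.1). Thus the map sends (1.1) to (2.1), and
$$\tau(x,y)=\mathbb E\,G(x,y)\qquad\text{under }\mu_a^{W,\varepsilon\mathbf 1}.$$

**Lemma 2.1 (conditioning).** *Let $V=U\sqcup S$. Given $b_U$, the matrix $G_S$ is distributed as the Green function of the model (2.1) on $S$, with the same $a$ and with*
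$$\widetilde W_{xy}=(W+WG^UW)_{xy}\quad(x\ne y),\qquad \tilde h=(h+WG^Uh)_S.$$

*Proof.* Let $\widetilde H=H_S-(WG^UW)_S$ be the Schur complement. Then $H>0$ if and only if $H_U>0$ and $\widetilde H>0$. Moreover $\det H=\det H_U\det\widetilde H$ and $G_S=\widetilde H^{-1}$. For every vector $w$,
$$\langle w,Gw\rangle=\langle w,G^Uw\rangle+\langle\tilde w,G_S\tilde w\rangle,\qquad\tilde w=(w+WG^Uw)_S.\tag{2.4}$$
Given $b_U$, the diagonal of $\widetilde H$ is a translate of $b_S$. Substitute these facts in (2.1). ∎

## 3. The case $n=1$

In this section $a=\frac12$, and we drop it from the notation.

### 3.1 Exact identities

We use the isomorphism theorem of [BHS, Theorem 1.2 and Remark 1.4]. Let $Y$ be the VRJP with weights $W$ on the finite set $V$. For $h>0$ the theorem states that
$$\int G(u,v)\,d\mu^{W,h}=\int_0^\infty\mathbf E_u\big[\mathbf 1_{Y_t=v}\,e^{-\langle h,\mathbf L_t\rangle}\big]dt.\tag{3.1}$$

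**Lemma 3.1.** *Let $b$ have law $\mu^{W,h}$, and let $p,q\in[0,\infty)^V$.*

*(i) The law of $b_U$ is $\mu^{W_U,h'}$, where $h'=(h+W\mathbf 1_{V\setminus U})_U$.*

*(ii) For $s\ge0$, the density of $\mu^{W,h+sq}$ with respect to $\mu^{W,h}$ is*
$$Z_s=\exp\Big(s\|q\|_1-s\langle q,Gh\rangle-\tfrac{s^2}2\langle q,Gq\rangle\Big).$$

*(iii) $\mathbb E\big[\langle p,Gq\rangle^{1/9}\big]\le C(\|p\|_1\|q\|_1)^{1/9}$.*

*(iv) The function $s\mapsto\mathbb E[Z_sG(u,v)]$ is convex and nonincreasing. Also $\mathbb E(Gh)_u\le1$, with equality if $h>0$.*

*Proof.* Consider the function
$$(2\pi)^{-|V|/2}\,\mathbf 1_{H>0}\,(\det H)^{-1/2}\exp\Big(-\tfrac12\big\langle H\mathbf 1-h,\,G(H\mathbf 1-h)\big\rangle\Big),\tag{3.2}$$
which is proportional to the density in (2.1). For $w=H\mathbf 1-h$ one has $w_U=H_U\mathbf 1-h'$ and $\tilde w=\widetilde H\mathbf 1-\tilde h$. By (2.4), the expression (3.2) is the product of the same expressions for $(H_U,h')$ and for $(\widetilde H,\tilde h)$.

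For one vertex, (3.2) has integral one, because $\int_0^\infty b^{-1/2}e^{-b/2-h^2/(2b)}db=\sqrt{2\pi}\,e^{-h}$. By induction it always has integral one. This proves (i) and (ii).

For (iii) we may assume $\|p\|_1=\|q\|_1=1$. From $\mathbb EZ_s=1$ we get
$$\mathbb E\big[1-e^{-s^2\langle q,Gq\rangle/2}\big]\le1-e^{-s}\le s.$$
Taking $s=r^{-1/2}$ gives $\mathbb P(\langle q,Gq\rangle>r)\le3r^{-1/2}$. The same holds for $p$. Now use $\langle p,Gq\rangle^2\le\langle p,Gp\rangle\langle q,Gq\rangle$.

By (ii) and monotone convergence, (3.1) extends to all $h\ge0$. The first claim of (iv) follows. For the second, multiply (3.1) by $h_v$, sum over $v$, and use $\frac d{dt}\langle h,\mathbf L_t\rangle=h_{Y_t}$. ∎

Now let $W$ be nearest-neighbour weights on $\mathbb Z^2$, and let $h\ge0$. By (i) there is a law for $b\in\mathbb R^{\mathbb Z^2}$ whose marginal on each finite $U$ is $\mu^{W_U,h'}$, with $h'=(h+W\mathbf 1_{U^c})_U$.

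We allow the weights to be random. Call the joint law of $(W,b)$ *admissible* if $h$ is deterministic, the $W_e$ are independent with $\mathbb EW_e\le\beta$, and $b$ has the above law given $W$. Zero weights are allowed, so the finite models of Theorem 1(a) are included.

**Theorem 3.2.** *For every admissible law and every finite $V\subset\mathbb Z^2$,*
$$\mathbb E\big[G^V(x,y)^{1/18}\big]\le Ce^{-m|x-y|},\qquad m=e^{-C(1+\beta)}.$$

### 3.2 A subadditive energy

A *region* $D$ is a finite union of unit cells of $\mathbb Z^2$. Let $E(D)$ consist of the bottom and left edges of its cells. Let $D^\circ$ be the set of vertices whose four adjacent cells all belong to $D$. Every edge touching $D^\circ$ lies in $E(D)$.

Let $\mathcal F_D$ be the $\sigma$-field generated by $(W_e)_{e\in E(D)}$ and $b_{D^\circ}$. If the regions $D_1,\dots,D_k$ pairwise share no cell, then the $\mathcal F_{D_j}$ are independent. Indeed, no edge joins two different sets $D_j^\circ$. So, given $W$, the marginal on their union factorizes, and its $j$th factor depends only on the weights in $E(D_j)$.

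For $U\subset D^\circ$ and $g:\mathbb Z^2\to\mathbb R^2$ define
$$\mathcal E_D^U(g)=\sum_{\{u,v\}\subset U^c}\Big(W_{uv}\mathbf 1_{uv\in E(D)}+(WG^UW)_{uv}\Big)|g(u)-g(v)|^2,\qquad\mathcal E_D=\mathcal E_D^{D^\circ}.$$
The form $\mathcal E_D$ involves only the values of $g$ on the boundary of $D$.

**Lemma 3.3.** *Suppose that $D_1,\dots,D_k$ tile $D$. If $g$ is measurable with respect to $\bigvee_j\mathcal F_{D_j}$, then*
$$\mathbb E\,\mathcal E_D(g)\le\sum_j\mathbb E\,\mathcal E_{D_j}(g).$$

*Proof.* For $U=\bigcup_jD_j^\circ$ we have $\mathcal E_D^U=\sum_j\mathcal E_{D_j}$. We add the remaining vertices of $D^\circ$ to $U$ one at a time.

Suppose $v$ is added to the current set $U$. For $u\notin U\cup\{v\}$ put $w_u=(W+WG^UW)_{uv}$. By (2.2), the form changes by
$$G^{U\cup\{v\}}(v,v)\sum_{\{u,u'\}}w_uw_{u'}|g(u)-g(u')|^2-\sum_uw_u|g(u)-g(v)|^2.$$
This is zero if all $w_u$ vanish. Otherwise apply Lemma 2.1 to the marginal on $U\cup\{v\}$. The reduced field at $v$ is at least $\sum_uw_u$. Hence Lemma 3.1(iv) gives
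$$\mathbb E\big[G^{U\cup\{v\}}(v,v)\mid W,b_U\big]\le\Big(\sum_uw_u\Big)^{-1}.$$
A weighted variance is at most the mean square distance to any point, so
$$\sum_{\{u,u'\}}w_uw_{u'}|g(u)-g(u')|^2\le\Big(\sum_uw_u\Big)\sum_uw_u|g(u)-g(v)|^2.$$
The conditional mean of the change is therefore nonpositive. ∎

Let $\iota(x)=x$. The running coupling is
$$\nu(\ell)=\sup\ \ell^{-2}\,\mathbb E\,\mathcal E_Q(\iota),$$
where the supremum is over admissible laws and squares $Q$ of $\ell\times\ell$ cells. Lemma 3.3 gives $\nu(k\ell)\le\nu(\ell)\le2\beta$ for all positive integers $k,\ell$.

### 3.3 The energy decreases strictly

Fix $\ell$ and put $\nu=\nu(\ell)$, which we may assume positive. Let $B$ be a square of side $L=16\ell$, and put $X=L^{-2}\mathcal E_B(\iota)$. Then $\mathbb EX\le\nu$. The next lemma says that $X$ fluctuates unless its mean is already much smaller than $\nu$.

**Lemma 3.4.** *If $\mathbb EX\ge\nu/2$, there is a bounded $\mathcal F_B$-measurable variable $\zeta$ with*
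$$\mathbb E\zeta=0,\qquad\mathbb E[\zeta X]\ge\frac{c\nu}{\sqrt{1+\nu}},\qquad\mathbb E[\zeta^2(X+\nu)]\le17\nu.$$

*Proof.* **Step 1: splitting $X$.** Let $D$ be the ring of the $60$ squares of side $\ell$ along the boundary of $B$. Put $I=B^\circ\setminus D^\circ$. Let $\mathcal F$ be generated by $(W_e)_{e\in E(B)}$ and $b_{D^\circ}$. For $z\in\partial B$ define vectors on $I$ by
$$q^z(u)=(W+WG^{D^\circ}W)_{zu},\qquad q=\sum_{z\in\partial B}q^z.$$
Let $\widetilde G$ be the $I\times I$ block of $G^{B^\circ}$. By Lemma 2.1, given $\mathcal F$, it is the Green function of a model on $I$ with a field $\tilde h\ge q$.

Split the paths in (2.2) according to whether they visit $I$. For $z,z'\in\partial B$ this gives
$$(WG^{B^\circ}W)_{zz'}=(WG^{D^\circ}W)_{zz'}+\langle q^z,\widetilde Gq^{z'}\rangle.$$
Thus $X=X'+X''$, where $X'$ is $\mathcal F$-measurable, $0\le X'\le L^{-2}\mathcal E_D(\iota)$, and
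$$X''=L^{-2}\sum_{\{z,z'\}\subset\partial B}|z-z'|^2\langle q^z,\widetilde Gq^{z'}\rangle\le\langle q,\widetilde Gq\rangle.$$
The distance from $I$ to $\partial B$ is $\ell$, so $\|q\|_1\le\ell^{-2}\mathcal E_D(\iota)$. Lemma 3.3 now yields
$$\mathbb EX'\le\tfrac{60}{256}\nu\le\tfrac\nu4,\qquad\mathbb E\|q\|_1\le60\nu.$$

Let $A=\{\|q\|_1>960\nu\}$, so that $\mathbb P(A)\le1/16$. If $\mathbb E[X;A]\ge\nu/8$, take $\zeta=\mathbf 1_A-\mathbb P(A)$. Then $|\zeta|\le1$ and $\mathbb E[\zeta X]\ge\nu/16$, and we are done. Otherwise
$$\mathbb E[X'';A^c]\ge\tfrac\nu2-\tfrac\nu4-\tfrac\nu8=\tfrac\nu8.\tag{3.3}$$

**Step 2: tilting the field.** Let $Z_s$ be the density from Lemma 3.1(ii) for the conditional model on $I$, in the direction $q$. Put
$$\varphi(s)=\mathbb E[Z_sX''\mid\mathcal F].$$
The variable $X''$ is a combination of entries of $\widetilde G$ with nonnegative $\mathcal F$-measurable coefficients. So $\varphi$ is convex and nonincreasing, by Lemma 3.1(iv). Since $\tilde h+sq\ge(1+s)q$, the same lemma gives
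$$\varphi(s)\le\frac{\mathbb E[Z_s\langle q,\widetilde G(\tilde h+sq)\rangle\mid\mathcal F]}{1+s}\le\frac{\|q\|_1}{1+s}.$$
Suppose $\varphi(0)>0$ and put $s_*=2\|q\|_1/\varphi(0)$. Then $s_*\ge2$ and $\varphi(s_*)\le\varphi(0)/2$. By convexity, on $A^c$ and for $0\le s\le1$,
$$\varphi(0)-\varphi(s)\ge\frac s{s_*}\cdot\frac{\varphi(0)}2\ge\frac{s\,\varphi(0)^2}{3840\,\nu}.$$
The resulting bound also holds if $\varphi(0)=0$.

Choose $s=(1+960\nu)^{-1/2}$ and
$$\zeta=\mathbf 1_{A^c}(1-Z_s).$$
This variable is bounded, and $\mathbb E[\zeta\mid\mathcal F]=0$. By (3.3) and the Cauchy–Schwarz inequality,
$$\mathbb E[\zeta X]=\mathbb E[\varphi(0)-\varphi(s);A^c]\ge\frac{s(\nu/8)^2}{3840\,\nu}\ge\frac{c\nu}{\sqrt{1+\nu}}.$$

**Step 3: the second moment.** Define $s'\in[0,2s]$ by $s'+s'^2/2=2s$. Since $\langle q,\widetilde G\tilde h\rangle\ge\langle q,\widetilde Gq\rangle$, the formula for $Z_s$ gives
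$$Z_s^2\le e^{s'^2\|q\|_1/2}Z_{s'}\le e^2Z_{s'}\quad\text{on }A^c.$$
Hence $\zeta^2\le1+e^2Z_{s'}$. Because $\varphi$ is nonincreasing, $\mathbb E[Z_{s'}(X+\nu)]\le\mathbb E[X+\nu]\le2\nu$. Therefore $\mathbb E[\zeta^2(X+\nu)]\le2(1+e^2)\nu\le17\nu$. ∎

**Proposition 3.5.** *The coupling $\nu$ satisfies (1.3) with $M=48$.*

*Proof.* Tile a square $\widehat B$ of side $3L=48\ell$ by nine squares of side $L$. Let $B$ be the central one, with centre $x_0$.

If $\mathbb EX<\nu/2$, Lemma 3.3 gives $L^{-2}\mathbb E\mathcal E_{\widehat B}(\iota)\le9\nu-\nu/2$, which suffices. Otherwise take $\zeta$ from Lemma 3.4, and set
$$\psi(x)=\big(1-\operatorname{dist}_\infty(x,B)/L\big)_+\,(x-x_0),\qquad g=\iota-r\zeta\psi,$$
where $r>0$ is a constant. The function $\psi$ is $4$-Lipschitz on $\widehat B$ and vanishes on its boundary. In particular $\mathcal E_{\widehat B}(g)=\mathcal E_{\widehat B}(\iota)$.

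On the central square, $L^{-2}\mathcal E_B(g)=(1-r\zeta)^2X$. For each of the other eight squares $B'$, the centred variable $\zeta$ is independent of $\mathcal F_{B'}$. The term linear in $\zeta$ then has mean zero, so
$$L^{-2}\,\mathbb E\,\mathcal E_{B'}(g)\le\nu\,(1+16r^2\,\mathbb E\zeta^2).$$
Lemma 3.3 gives
$$L^{-2}\,\mathbb E\,\mathcal E_{\widehat B}(\iota)\le9\nu-2r\,\mathbb E[\zeta X]+128r^2\,\mathbb E[\zeta^2(X+\nu)].$$
Take $r$ to be a small absolute multiple of $(1+\nu)^{-1/2}$. The right side is then at most $9\nu-c\nu/(1+\nu)$. Divide by $9$ and take the supremum. ∎

By (1.4),
$$\nu(48^j)\le e^{4\beta-cj}.\tag{3.4}$$

### 3.4 Proof of Theorem 3.2

**Crossing weights.** Fix $\ell\ge2$. For $\alpha\in\mathbb Z^2$ let $Q_\alpha=\ell\alpha+\{0,\dots,\ell\}^2$. Let $D_\alpha$ be the ring of eight squares of side $\ell$ around $Q_\alpha$. Put $Q_\alpha^*=Q_\alpha\cup D_\alpha^\circ$ and
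$$T_\alpha=\sum_{u\in Q_\alpha,\ v\notin Q_\alpha^*}(WG^{D_\alpha^\circ}W)_{uv}.$$
Then $T_\alpha\le\ell^{-2}\mathcal E_{D_\alpha}(\iota)$, so $\mathbb ET_\alpha\le8\nu(\ell)$.

The variables $T_\alpha$ with $\alpha$ in one residue class modulo $3$ are independent. Hölder's inequality over the nine classes gives, for distinct $\alpha_0,\dots,\alpha_{k-1}$,
$$\mathbb E\prod_{i<k}T_{\alpha_i}^{1/9}\le(8\nu(\ell))^{k/9}.\tag{3.5}$$

**Path decomposition.** Let $k=\lfloor|x-y|_\infty/(2\ell)\rfloor$, and fix $\alpha_0$ with $x\in Q_{\alpha_0}$. To each path from $x$ to $y$ in $V$ we attach labels $\alpha_1,\dots,\alpha_k$ as follows.

Given $\alpha_i$ with $i<k$, follow the path from its last visit to $Q_{\alpha_i}$ until it first leaves $Q_{\alpha_i}^*$. By a fixed rule, choose $\alpha_{i+1}$ so that $Q_{\alpha_{i+1}}$ contains the exit point and $|\alpha_{i+1}-\alpha_i|_\infty=2$. The exit does occur, because the choice of $k$ ensures $y\notin Q^*_{\alpha_i}$.

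The exit point lies in none of $Q_{\alpha_0},\dots,Q_{\alpha_i}$, so the labels are distinct. There are at most $16^k$ label sequences. Fix one, and define
$$U_i=V\setminus\bigcup_{j<i}Q_{\alpha_j},\qquad B_i=U_i\cap Q_{\alpha_i},\qquad A_i=U_{i+1}\cap D_{\alpha_i}^\circ.$$
Let $K_i$ be the $B_i\times B_{i+1}$ block of $WG^{A_i}W$, extended by zero. By (2.2), the paths with these labels have total weight at most
$$\Pi=\big\langle\delta_x,\ G^{U_0}K_0\,G^{U_1}K_1\cdots K_{k-1}G^{U_k}\delta_y\big\rangle.$$

**Decoupling.** Define nonnegative vectors by
$$p_0=\delta_x,\quad p_{i+1}=K_i^{\mathsf T}\mathbf 1,\qquad q_k=\delta_y,\quad q_i=K_iG^{U_{i+1}}q_{i+1}.$$
With the convention $0/0=0$, put
$$R_i=\frac{\langle p_i,G^{U_i}q_i\rangle}{\|p_i\|_1\|q_i\|_1}.$$
We have $\Pi=R_0\|q_0\|_1$ and $\|q_i\|_1=R_{i+1}\|p_{i+1}\|_1\|q_{i+1}\|_1$. Also $\|p_{i+1}\|_1\le T_{\alpha_i}$. Hence
$$\Pi\le\prod_{i=0}^kR_i\ \prod_{i=0}^{k-1}T_{\alpha_i}.$$

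Put $B_i'=B_i$ for $i<k$, and $B_k'=B_k\cup\{y\}$. The vectors $p_i$ and $q_i$ are supported in $B_i'$. They do not depend on $b_{B_i'}$, because $A_{i-1}$ and $U_{i+1}$ (whenever they occur) are disjoint from $B_i'$. For $j>i$, the variable $R_j$ depends only on $W$ and $b_{U_j}$, so it does not depend on $b_{B_i'}$ either.

Since $G^{U_i}\le G^V$ entrywise, Lemmas 2.1 and 3.1(iii) give
$$\mathbb E\big[R_i^{1/9}\mid W,b_{V\setminus B_i'}\big]\le C.$$
Applying this for $i=0,1,\dots,k$ in that order yields $\mathbb E\prod_iR_i^{1/9}\le C^{k+1}$.

Combine this with (3.5) by the Cauchy–Schwarz inequality, and sum over the label sequences. We obtain
$$\mathbb E\big[G^V(x,y)^{1/18}\big]\le C\big(C\nu(\ell)^{1/18}\big)^k.$$
By (3.4), there is $\ell=48^j$ with $1\le j\le C(1+\beta)$ for which the right side is at most $C2^{-k}$. ∎

### 3.5 Proof of Theorem 1(a)

Lemma 3.1(iv) gives
$$\sum_y\tau(x,y)=\varepsilon^{-1},\tag{3.6}$$
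which covers the upper bound for $x=y$.

For $x\ne y$ put $r=(G^{V\setminus\{y\}}W)_{xy}$. By (2.2), $G(x,y)=rG(y,y)$. Given $b_{V\setminus\{y\}}$, the reduced field at $y$ is at least $\varepsilon(1+r)$. Lemma 3.1(iv) and Theorem 3.2 therefore give
$$\varepsilon\,\tau(x,y)\le\mathbb E\frac r{1+r}\le\min\{1,\mathbb E[r^{1/18}]\}\le\min\{1,\,C\beta^{1/18}e^{-m|x-y|}\}.$$
Now use $\min\{1,z\}\le z^{1/(1+\beta)}$. This proves the upper bound with $m/(1+\beta)$ in place of $m$, which still has the required form. We rename it $m$.

For the lower bound, take $R=Cm^{-2}$. By the upper bound, the points with $|y-x|\le R$ contribute at least half of (3.6). By positive definiteness,
$$\tau(x,y)^2\le\tau(x,x)\tau(y,y)\le\tau(x,x)/\varepsilon.$$
It follows that $\tau(x,x)\ge cm^8/\varepsilon$. Increase the constant in the definition of $m$ to conclude. ∎

### 3.6 Proof of Theorem 2

By [ST, Theorem 1], the ERRW is the jump chain of a VRJP with independent weights $W_e\sim\mathrm{Gamma}(w_e,1)$. For the VRJP itself, take $W_e=w_e$. In both cases the law of $(W,b)$ with $h=0$ is admissible.

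Let $V_k=[-k,k]^2\cap\mathbb Z^2$. By [SZ, Theorem 1], the limits
$$\widehat G=\lim_kG^{V_k},\qquad\Psi=\lim_kG^{V_k}W\mathbf 1_{V_k^c}$$
exist almost surely. The same theorem shows that, when $\Psi=0$, the jump chain started at $0$ is a mixture of the reversible chains with conductances
$$\gamma_{uv}=W_{uv}\widehat G(0,u)\widehat G(0,v).$$

Theorem 3.2 and the Cauchy–Schwarz inequality show that $\mathbb E[(G^{V_k}W\mathbf 1_{V_k^c})_x^{1/36}]\to0$ for each $x$. So $\Psi=0$ almost surely.

Monotone convergence and Hölder's inequality give
$$\mathbb E[\gamma_{uv}^{1/54}]\le C\beta^{1/54}e^{-2m|u|/3}.$$
By Markov's inequality and the Borel–Cantelli lemma, $\gamma_{uv}\le e^{-m|u|}$ for all but finitely many edges. The reversible measure $\pi(u)=\sum_v\gamma_{uv}$ is thus summable, which is positive recurrence.

Finally, given $\gamma$, reversibility shows that $\mathbf P_0(\omega_k=u)\le\pi(u)/\pi(0)$ for all $k$. Another application of Borel–Cantelli gives $|\omega_k|=O(\log k)$. ∎

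## 4. The case $n\ge2$

Now $a\ge\frac32$. Put $\rho=2a-2=2n-3$, and note that $\rho\ge n/2$. The independence used in Section 3 is lost. In exchange, $G$ is integrable and the measure (2.1) is log-concave.

### 4.1 Bounds on an arbitrary graph

**Lemma 4.1.** *For every model (2.1) with $a\ge\frac32$, every $x\in V$ and every nonempty $A\subset V$,*
$$\mathbb E\big[G(x,x)\mid b_{V\setminus\{x\}}\big]\le\frac1\rho,\qquad\mathbb E\big[\|G_A\|^{4/3}\big]\le9\big(\mathbb E\|G_A\|\big)^{4/3}.$$

*Proof.* By Lemma 2.1, the conditional density of $r=1/G(x,x)$ is proportional to
$$r^{a-1}e^{-r/2}e^{-\tilde h^2/(2r)}.$$
The last factor is nondecreasing, so $r$ stochastically dominates a $\chi^2$ variable with $2a$ degrees of freedom. This gives the first bound. It also shows that $Y:=\|G_A\|\le\operatorname{Tr}G$ has a finite moment of order $4/3$, since $4/3<a$.

Write the density (2.1) as $e^{-\Phi}$ on the open convex set $\{H>0\}$. The function $\langle h,Gh\rangle$ is convex in $b$. So for a diagonal perturbation $\Delta$ of $H$,
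$$\Phi''(\Delta,\Delta)\ge(a-1)\|G^{1/2}\Delta G^{1/2}\|_{\mathrm{HS}}^2\ge\tfrac12\|G^{1/2}\Delta G^{1/2}\|^2.$$
The derivative of $G$ in this direction is $-G\Delta G$. As a quadratic form it lies between $\pm\|G^{1/2}\Delta G^{1/2}\|\,G$. Thus the locally Lipschitz function $Y$ satisfies, almost everywhere,
$$|\partial_\Delta Y|\le Y\,\|G^{1/2}\Delta G^{1/2}\|.$$
For $F=Y^{2/3}$ these two estimates give $\langle\nabla F,(\Phi'')^{-1}\nabla F\rangle\le\frac89F^2$.

The Brascamp–Lieb inequality [BL; see BoL for convex domains] states that, for $\Phi''>0$ and locally Lipschitz $F\in L^2$,
$$\operatorname{Var}F\le\mathbb E\langle\nabla F,(\Phi'')^{-1}\nabla F\rangle.$$
Hence $\mathbb EF^2\le9(\mathbb EF)^2\le9(\mathbb EY)^{4/3}$. ∎

**Remark.** For $x\ne y$, (2.2) gives $G(x,y)=G(x,x)\sum_zW_{xz}G^{V\setminus\{x\}}(z,y)$. The first bound then yields $\tau(x,y)\le\rho^{-1}\sum_zW_{xz}\tau(z,y)$. So in every dimension $d$ there is exponential decay for $\beta<(2n-3)/(2d)$. This enlarges the range $\beta\le c/n$ of [DDF] by a factor of order $n^2$.

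### 4.2 The running coupling

In this section an *$\ell$-block* is a translate of $\{1,\dots,\ell\}^2$. Consider models on finite sets $V\subset\mathbb Z^2$ with arbitrary weights and fields. Call such a model *regular on $A\subset V$* if
$$W_{uv}\le\beta\,\mathbf 1_{u\sim v}\qquad\text{for all }u\in A,\ v\in V.$$
Define
$$\sigma(\ell)=\beta\ell^{-2}\sup\mathbb E\|G_Q\|,$$
where the supremum is over $\ell$-blocks $Q$ and models regular on $Q$. By Lemma 4.1, $\sigma(\ell)\le\beta/\rho$.

Since $\|G_A\|=\|G^{1/2}\mathbf 1_AG^{1/2}\|$, where $\mathbf 1_A$ acts by multiplication, we also have
$$\|G_A\|\le\sum_j\|G_{A_j}\|\qquad\text{whenever }A\subset\bigcup_jA_j.\tag{4.1}$$

**Proposition 4.2.** *The coupling $\sigma$ satisfies (1.3) for an absolute integer $M$.*

*Proof.* Let $Q$ be an $M\ell$-block, divided into $M^2$ blocks $Q_j$ of side $\ell$. Take a model regular on $Q$, and put
$$\lambda=\|G_Q\|,\qquad\lambda_j=\|G_{Q_j}\|,\qquad\theta=\sigma(\ell)\ell^2/\beta.$$
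Then $\mathbb E\lambda_j\le\theta$. It suffices to prove
$$\mathbb E\lambda\le M^2\theta-\frac{c\,\theta}{1+\sigma(\ell)}.\tag{4.2}$$
We may assume $\mathbb E\lambda\ge M^2\theta/2$, since otherwise (4.2) is clear.

**Step 1: an event of positive probability.** By Hölder's inequality and Lemma 4.1,
$$\tfrac12\mathbb E\lambda\le\mathbb E\big[\lambda;\lambda\ge\tfrac12\mathbb E\lambda\big]\le9^{3/4}\,\mathbb E\lambda\cdot\mathbb P\big(\lambda\ge\tfrac12\mathbb E\lambda\big)^{1/4}.$$
Thus $\mathbb P(\lambda\ge M^2\theta/4)\ge c_0:=2^{-4}9^{-3}$.

The sum of the $\lambda_j$ along one row or column has $L^{4/3}$ norm at most $9^{3/4}M\theta$. So the probability that one of these $2M$ sums exceeds $M^2\theta/64$ is at most $CM^{-1/3}$. Fix $M$ so large that this is at most $c_0/2$.

With probability at least $c_0/2$, then, $\lambda\ge M^2\theta/4\ge\theta$ and every row and column sum is at most $\lambda/16$. Call this event $\mathcal A$.

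**Step 2: the top eigenvector is spread out.** Let $\phi$ be a unit eigenvector of $G_Q$ with eigenvalue $\lambda$, extended by zero. Put $u=G\phi/\lambda$. Then
$$u=\phi\text{ on }Q,\qquad Hu=\phi/\lambda,\qquad\langle u,Hu\rangle=1/\lambda.$$
Let $\phi_j=\mathbf 1_{Q_j}\phi$ and $\pi_j=\|\phi_j\|^2$. The Cauchy–Schwarz inequality gives
$$\lambda_j\pi_j\ge\langle\phi_j,G\phi_j\rangle\ge\frac{\langle\phi_j,u\rangle^2}{\langle u,Hu\rangle}=\lambda\pi_j^2.$$
Hence $\lambda_j\ge\lambda\pi_j$ for all $j$.

On $\mathcal A$, each row and each column therefore has $\pi$-mass at most $1/16$. The *interior* blocks, meaning those outside the first and last rows and columns, have total mass at least $3/4$. Choose a median column for this mass. Let $S_1$ and $S_2$ be the unions of the interior blocks strictly to its left and strictly to its right. Each has mass at least $\frac38-\frac1{16}\ge\frac14$.

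**Step 3: a spin wave.** On $\mathcal A$, for $i=1,2$, put
$$f_i=\big(1-\operatorname{dist}_\infty(\cdot,S_i)/\ell\big)_+,\qquad k_i=\sum_xf_i(x)\phi_x^2\in[\tfrac14,1].$$
Set $f=k_2f_1-k_1f_2$ and $v=fu$. The function $f$ vanishes outside $Q$ and on the outermost layer of $Q$. It satisfies $|f|\le1$, it changes by at most $2/\ell$ along an edge, and it equals $k_2$ on $S_1$.

By construction $\langle v,Hu\rangle=\lambda^{-1}\sum_xf_x\phi_x^2=0$. By (2.3) and regularity on $Q$,
$$\langle v,Hv\rangle\le\lambda^{-1}+8\beta\ell^{-2}.$$
Bessel's inequality for the vector $G\phi_j$, in the inner product defined by $H$, gives
$$\lambda_j\pi_j\ge\langle\phi_j,G\phi_j\rangle\ge\lambda\pi_j^2+\frac{\langle\phi_j,v\rangle^2}{\langle v,Hv\rangle}.$$
For $Q_j\subset S_1$ we have $\langle\phi_j,v\rangle=k_2\pi_j$. For the other blocks we use $\lambda_j\ge\lambda\pi_j$. Summing over $j$, we find that on $\mathcal A$,
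$$\sum_j\lambda_j-\lambda\ \ge\ \frac1{64(\lambda^{-1}+8\beta\ell^{-2})}\ \ge\ \frac{\theta}{64(1+8\sigma(\ell))}.$$
Off $\mathcal A$ the left side is nonnegative, by (4.1). Taking expectations proves (4.2). ∎

By (1.4) there is an absolute constant $\kappa>0$ such that
$$\sigma(\ell)\le\ell^{-2\kappa}\ \text{ and }\ \beta/\rho\le\ell\qquad\text{whenever }\ell=M^k,\ k\ge C(1+\beta/n).\tag{4.3}$$

### 4.3 Proof of Theorem 1(b)

Fix an absolute integer $N\ge2$ with $\kappa(N-1)\ge24$. From now on, constants may depend on $N$. Take $\ell$ as in (4.3), and put
$$\delta=\ell^{-\kappa},\qquad L=4N^2\ell.$$
Fix $x\in V$ and let $\Lambda=\{w:|w-x|_\infty\le L\}$. Adding isolated vertices does not change the model on $V$, so we may assume $\Lambda\subset V$. Write $\mathbb E'$ and $\mathbb P'$ for conditioning on $b_{V\setminus\Lambda}$. We first prove
$$\mathbb E'[\beta G(x,z)]\le C\ell^{-2}\qquad\text{if }|z-x|_\infty=L.\tag{4.4}$$

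**Step 1: finding a good annulus.** For $1\le i,j\le N$ let
$$S_{i,j}=\big\{w:\big||w-x|_\infty-3Ni\ell\big|\le j\ell\big\},\qquad A_i=S_{i,N}.$$
Let $A_i^+$ be $A_i$ together with its neighbours. This set lies in $\Lambda$ and is disjoint from the other annuli. Call $A_i$ *good* if
$$2\beta\ell^{-2}\|G^{A_i}\|\le\delta.$$
This event depends only on $b_{A_i}$.

Condition on $b$ outside $A_i^+$. The reduced model of Lemma 2.1 is regular on $A_i$, because no vertex of $A_i$ is adjacent to a conditioned vertex. The annulus $A_i$ is a union of at most $C$ blocks of side $\ell$. By (4.1), Markov's inequality and (4.3), the conditional probability that $A_i$ is not good is at most $C\sigma(\ell)/\delta\le C\delta$.

Applying this to the annuli one after another gives
$$\mathbb P'(\text{no }A_i\text{ is good})\le C\delta^N.\tag{4.5}$$

**Step 2: decay across a good annulus.** Let $u=G(\cdot,z)$ and $Y=\beta\|G_\Lambda\|$. Then $Hu=\delta_z$ and $\beta\|\mathbf 1_\Lambda u\|\le Y$.

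Suppose $A_i$ is good. For $j<N$, use (2.3) with $f=(1-\operatorname{dist}_\infty(\cdot,S_{i,j})/\ell)_+$. This function is supported in $A_i$ and vanishes at $z$. Hence
$$\|\mathbf 1_{S_{i,j}}u\|^2\le\|G^{A_i}\|\,\langle fu,Hfu\rangle\le2\beta\ell^{-2}\|G^{A_i}\|\,\|\mathbf 1_{S_{i,j+1}}u\|^2\le\delta\,\|\mathbf 1_{S_{i,j+1}}u\|^2.$$
It follows that $\|\mathbf 1_{S_{i,1}}u\|^2\le\delta^{N-1}\|\mathbf 1_\Lambda u\|^2$.

Next take $f$ equal to $1$ on $\{|w-x|_\infty\le3Ni\ell\}$ and decreasing linearly to $0$ over the next $\ell$ layers. The same computation gives
$$u_x^2\le2\beta\ell^{-2}\|G^\Lambda\|\,\|\mathbf 1_{S_{i,1}}u\|^2\le Y\delta^{N-1}\|\mathbf 1_\Lambda u\|^2.$$
Thus $(\beta u_x)^2\le\delta^{N-1}Y^3$. We always have $\beta u_x\le Y$. Combining the two bounds yields
$$\beta G(x,z)\le\delta^{(N-1)/4}\,Y^{5/4}+Y\,\mathbf 1_{\{\text{no }A_i\text{ is good}\}}.$$

By Lemmas 2.1 and 4.1 and by (4.3),
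$$\big(\mathbb E'[Y^{4/3}]\big)^{3/4}\le C\,\mathbb E'Y\le C\beta|\Lambda|/\rho\le C\ell^3.$$
Hölder's inequality and (4.5) now give
$$\mathbb E'[\beta G(x,z)]\le C\ell^4\delta^{(N-1)/4}\le C\ell^{-2}.$$
This proves (4.4).

**Step 3: iteration.** For $y\notin\Lambda$, decompose the paths in (2.2) at their last visit to $\Lambda$:
$$G(x,y)=\sum_{z\in\Lambda,\ z'\notin\Lambda}G(x,z)\,W_{zz'}\,G^{V\setminus\Lambda}(z',y).$$
The last factor depends only on $b_{V\setminus\Lambda}$, and it is at most $G(z',y)$. The sum has at most $C\ell$ nonzero terms. By (4.4),
$$\tau(x,y)\le\frac C\ell\ \max_{|z'-x|_\infty=L+1}\tau(z',y).$$
Choose $\ell$ in (4.3) so that $C/\ell\le\frac12$ and $\log\ell\le C(1+\beta/n)$. By Lemma 4.1 and positive definiteness, $\tau\le1/\rho$ everywhere. Iterating the last inequality therefore gives
$$\tau(x,y)\le\rho^{-1}\,2^{-\lfloor|x-y|_\infty/(L+1)\rfloor}.$$
Since $L\le\exp(C(1+\beta/n))$, this is Theorem 1(b). ∎
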